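\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\td}{\widetilde}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tors}{Tors}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Large homology of triangulated manifolds with few vertices}
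\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
How much homology can a triangulated manifold with $n$ vertices have? In a simplicial complex, the rank of $H_k$ and the logarithm of the order of its torsion can be of order $n^{k+1}$, and no larger. For $k\geq 2$, we prove that the same holds for closed manifolds of any fixed dimension $d\geq 3k+1$, and that every finitely generated abelian group occurs with the optimal number of vertices, up to a constant factor. We also show that K\"uhnel's generalization of Heawood's inequality is sharp up to a constant factor whenever $d\geq 3k$.
\end{abstract}

\maketitle

\section{Introduction}

Heawood's inequality says that a closed surface triangulated with $n$ vertices has first Betti number $O(n^2)$, and the triangulations of Ringel and Jungerman show that this is the right order~\cite{ringel,jungerman-ringel}. K\"uhnel conjectured analogous inequalities in all dimensions (see~\cite{lutz}). For a closed $d$-manifold with $n$ vertices and $1\leq k<d/2$, they read
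\begin{equation}\label{eq:kuhnel}
\binom{d+2}{k+1}\,\beta_k\ \leq\ \binom{n-d+k-2}{k+1}.
\end{equation}
See~\cite{novik-swartz,murai,adiprasito} for proofs. Examples to match these bounds have been much harder to come by, and this leads to two extremal problems.

\begin{question}\label{q:betti}
Fix $k\geq 2$ and $d$. Are there triangulated closed $d$-manifolds with $n\to\infty$ vertices for which $\beta_k$ has order $n^{k+1}$?
\end{question}

\begin{question}\label{q:group}
Fix $k\geq 2$. Given a finitely generated abelian group $G$, how many vertices are needed for a triangulated closed manifold $M$ with $H_k(M)\cong G$?
\end{question}

We answer Question~\ref{q:group} up to a constant factor, and we answer Question~\ref{q:betti} affirmatively for all $d\geq 3k$. The dimensions $2k\leq d<3k$ in Question~\ref{q:betti} remain open.

We measure a finitely generated abelian group by its \textbf{size}
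\[
\|G\|:=\rank G+\log_2|\Tors G|.
\]
Homology has integer coefficients, and all triangulated manifolds are simplicial complexes whose links are PL spheres or balls.

\begin{theorem}\label{thm:main}
Let $k\geq 2$ and $d\geq 3k$. There is a constant $C=C(k,d)$ with the following properties.
\begin{enumerate}
\item If $d\geq 3k+1$, then for every nonzero finitely generated abelian group $G$ there is a closed $(k-1)$-connected triangulated $d$-manifold $M$ with $H_k(M)\cong G$ and with at most $C\|G\|^{1/(k+1)}$ vertices.
\item For every $b\geq 1$, the connected sum of $b$ copies of $S^k\times S^{d-k}$ has a triangulation with at most $Cb^{1/(k+1)}$ vertices.
\end{enumerate}
\end{theorem}

Apart from the value of $C$, both bounds are optimal, even among arbitrary simplicial complexes with the same $H_k$; see Lemma~\ref{lem:lower}.

We obtain $M$ as the boundary of a manifold $W$. This is built by attaching up to about $n^{k+1}$ handles of index $k$ and $k+1$ to a contractible manifold with $O(n)$ vertices. The difficulty is that there are only $O(n^k)$ simplices with at most $k$ vertices. The handles must therefore share these small simplices, without sharing any others and without spoiling any link. We place the handles along a grid in $\R^{k+1}$ and label each of their vertices by the value of one linear form on the grid. The forms are in general position, so $k+1$ labels determine the place of a handle. To fit the handles onto a manifold, we thicken everything by zonotopes whose edge directions are these same linear forms.

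For simplicial complexes that need not be manifolds, the corresponding statements are known. Kalai showed that $\log|\Tors H_k|$ can have order $n^{k+1}$~\cite{kalai}. Newman then realized every finite abelian group $G$ as the torsion of $H_k$ of a complex with $O(\|G\|^{1/(k+1)})$ vertices~\cite{newman}. Theorem~\ref{thm:main}(1) is the manifold version of Newman's theorem, and we take two ideas from his proof. One is to present $G$ by repeated doubling. The other is to merge the vertices of a bounded degree complex while keeping its $k$-simplices distinct. Newman merges vertices by a random coloring, which gives no control of the links. Our zonotopes come from the Cayley trick~\cite{hrs}.

Among manifolds, small triangulations are known for a single product of spheres~\cite{klee-novik}, for certain manifolds with large $\beta_1$~\cite{datta-singh}, and in many individual cases~\cite{lutz}. Products of surfaces and spheres give Betti numbers of order $n^2$. We are not aware of an earlier family of triangulated manifolds of fixed dimension in which the size of a homology group grows faster than quadratically in the number of vertices.

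\subsection{Consequences and the remaining dimensions}\label{subsec:consequences}
Connected sums let us prescribe several homology groups at once.

\begin{corollary}\label{cor:several}
Fix $k\geq 2$ and $d\geq 3k+1$, and let $G_2,\dots,G_k$ be finitely generated abelian groups. Consider the closed simply connected triangulated $d$-manifolds $M$ with $H_j(M)\cong G_j$ for $2\leq j\leq k$. Up to a factor bounded in terms of $d$, the least number of vertices of such a manifold is
\[
1+\sum_{j=2}^k\|G_j\|^{1/(j+1)}.
\]
\end{corollary}

Since every cyclic group up to a given order occurs, we also get many different manifolds.

\begin{corollary}\label{cor:count}
For each $d\geq 7$ there is a $c>0$ such that, for large $n$, the closed simply connected triangulated $d$-manifolds with at most $n$ vertices represent at least $2^{cn^{\lceil d/3\rceil}}$ homotopy types.
\end{corollary}

We believe that the restriction $d\geq 3k$ comes from our method. Boundaries of cyclic polytopes already have enough faces in dimension $2k+1$, and we expect the following.

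\begin{conjecture}\label{conj:range}
Theorem~\ref{thm:main}(2) holds for all $d\geq 2k+1$, and Theorem~\ref{thm:main}(1) holds for all $d\geq 2k+2$.
\end{conjecture}

\smallskip

In \S\ref{sec:background} we collect the PL topology that we need and prove the lower bound. In \S\ref{sec:zonotopes} we thicken a complex by zonotopes and give a condition under which the result is a manifold. In \S\ref{sec:construction} we construct one periodic system of handles which contains a presentation of every $G$. The handles are attached in \S\ref{sec:handles}, and Theorem~\ref{thm:main} and its corollaries are deduced in \S\ref{sec:proof}. We close with open questions in \S\ref{sec:questions}.

\section{Background and Notation}\label{sec:background}

\subsection{PL manifolds}
Manifolds are compact and piecewise linear, and they may have boundary. Our reference is~\cite{rourke-sanderson}. In any PL triangulation of a manifold, all links are PL spheres or balls. We use the same letter for a complex and its underlying polyhedron, and $\Delta^j$ denotes a $j$-simplex.

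\begin{defn}
A manifold is \textbf{thin} if it is connected and collapses onto a subpolyhedron of codimension at least $3$. A manifold $X$ has \textbf{property $(*)$} if $X$ and $\partial X$ are connected and $\pi_1(\partial X)\to\pi_1(X)$ is an isomorphism.
\end{defn}

The following are standard consequences of regular neighborhood theory and general position~\cite[Chapters 3 and 5]{rourke-sanderson}.

\begin{fact}\label{fact:pl}
\leavevmode
\begin{enumerate}
\item A collapsible manifold is a ball.
\item A thin manifold $B$ is a regular neighborhood of a polyhedron of codimension at least $3$ in its interior. Hence $B$ has property $(*)$. If moreover $B$ lies in a closed connected manifold $N$ of the same dimension, then $\overline{N\setminus B}$ is a connected manifold with boundary $\partial B$, and its inclusion in $N$ induces an isomorphism on $\pi_1$.
\end{enumerate}
\end{fact}

\begin{lemma}\label{lem:glue}
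Let $X_1,X_2$ be $D$-manifolds with property $(*)$. Suppose that $B=X_1\cap X_2$ is a thin $(D-1)$-manifold contained in $\partial X_1\cap\partial X_2$. Then $X_1\cup X_2$ is a $D$-manifold with property $(*)$.
\end{lemma}

\begin{proof}
Gluing two manifolds along a codimension zero submanifold of their boundaries gives a manifold. Its boundary is the union of the two manifolds $\overline{\partial X_i\setminus B}$ along $\partial B$. By Fact~\ref{fact:pl}(2), the inclusions $\partial B\to B$ and $\overline{\partial X_i\setminus B}\to X_i$ are maps of connected spaces which induce isomorphisms on $\pi_1$. Now apply van Kampen's theorem.
\end{proof}

When everything is triangulated, the condition $B\subset\partial X_i$ means that every $(D-1)$-simplex of $B$ lies in exactly one $D$-simplex of $X_i$.

\subsection{The size of homology}
The lower bound is well known (compare~\cite{kalai,newman}), and we include the short argument.

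\begin{lemma}\label{lem:lower}
If $X$ is a simplicial complex with $n$ vertices, then $\|H_k(X)\|\leq \log_2(k+2)\binom{n}{k+1}$.
\end{lemma}

\begin{proof}
Let $s$ be the rank of the boundary matrix $\partial\colon C_{k+1}(X)\to C_k(X)$. The torsion of $H_k(X)$ is that of the cokernel of $\partial$, so its order is the greatest common divisor of the $s\times s$ minors. Each column of $\partial$ has length $\sqrt{k+2}$, so Hadamard's inequality gives $|\Tors H_k(X)|\leq (k+2)^{s/2}$. Finally, $s+\rank H_k(X)\leq\binom{n}{k+1}$.
\end{proof}

\section{Zonotopes over a simplicial complex}\label{sec:zonotopes}

In this section we replace each point of a complex by a zonotope in $\R^r$, where $r\geq 3$ is fixed. The result has a triangulation with many simplices but few vertices.

\begin{defn}
A \textbf{decoration} of a finite simplicial complex $F$ assigns to each vertex $v$ a vector $\lambda_v\in\Z^r$, a real number $c_v$, and a finite set $J_v$ of at least two consecutive integers. We require that any $r$ or fewer vertices of a simplex have linearly independent vectors, and that $1$ and the numbers $c_v$ be linearly independent over $\Q$.
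\end{defn}

For a simplex $\sigma$ of a decorated complex $F$, set
\[
T(\sigma):=\conv\{(v,a\lambda_v): v\in\sigma,\ a\in J_v\}\subset\sigma\times\R^r,
\]
and let $T(F)\subset F\times\R^r$ be the union of these polytopes. The fiber of $T(F)$ over a point $\sum t_vv$ of $F$ is the zonotope $\sum t_v\conv(J_v)\lambda_v$. It has dimension $r$ as soon as at least $r$ of the $t_v$ are nonzero. In particular, the part of $T(F)$ over a subcomplex $F'$ is $T(F')$.

A choice of $a_v\in J_v$ for each $v$ gives a section $F\to T(F)$, which sends $v$ to $(v,a_v\lambda_v)$ and is affine on simplices. The fibers are convex, so $T(F)$ deformation retracts onto this section, compatibly with all subcomplexes.

\subsection{When $T(F)$ is a manifold}
The fibers degenerate over small simplices. This does no harm provided that it happens on the boundary.

\begin{defn}
A triangulated manifold $F$ is \textbf{shallow} if it is connected and every simplex with fewer than $r$ vertices lies in $\partial F$.
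\end{defn}

\begin{lemma}\label{lem:graph}
Let $X$ be an $m$-manifold, and let $h\colon X\to[0,\infty)$ be a PL function which is positive on the interior of $X$. Then $E=\{(x,t):0\leq t\leq h(x)\}$ is an $(m+1)$-manifold which collapses onto $X\times\{0\}$.
\end{lemma}

\begin{proof}
Triangulate $X$ so that $h$ is affine on simplices. Over each simplex on which $h$ is not identically zero, $E$ is a convex cell. We collapse these cells from their top faces in order of decreasing dimension, and we are left with $X\times\{0\}$.

We prove that $E$ is a manifold by induction on $m$. This is clear at points $(x,t)$ with $h(x)>0$, which covers the case $m=0$. Suppose that $h(x)=0$, and subdivide so that $x$ is a vertex. Then $x\in\partial X$, so the link $\Lambda$ of $x$ is an $(m-1)$-ball. Over the star of $x$, the set $E$ is the cone with apex $(x,0)$ and base $E|_\Lambda$. The open segment from $x$ to an interior point of $\Lambda$ lies in the interior of $X$, so $h$ is positive on the interior of $\Lambda$. By induction, $E|_\Lambda$ is an $m$-manifold which collapses onto the ball $\Lambda$. It is a ball by Fact~\ref{fact:pl}(1), and so $E$ is a manifold at $(x,0)$.
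\end{proof}

\begin{proposition}\label{prop:manifold}
Let $F$ be a decorated shallow $f$-manifold. Then $T(F)$ is a thin $(f+r)$-manifold, and $T(\partial F)\subset\partial T(F)$. If $F$ is orientable, then so is $T(F)$.
\end{proposition}

\begin{proof}
Let $E_j\subset F\times\R^j$ be the image of $T(F)$ when the last $r-j$ coordinates are forgotten. We show by induction that $E_j$ is an $(f+j)$-manifold which collapses onto a copy of $F$. This holds for $E_0=F$.

By convexity, $E_{j+1}=\{(x,t):x\in E_j,\ g(x)\leq t\leq h(x)\}$ for two functions $g,h$ on $E_j$. Over each simplex of $F$, these are the lower and upper envelopes of a polytope, so they are PL. Let $x=(p,y)$ be an interior point of the manifold $E_j$. By invariance of domain, $p$ is an interior point of $F$, and $y$ is an interior point of the fiber of $E_j$ over $p$. Since $F$ is shallow, the fiber of $E_{j+1}$ over $p$ is a convex body of dimension $j+1$. Hence $g(x)<h(x)$. Applying Lemma~\ref{lem:graph} to $h-g$ completes the induction.

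Thus $T(F)=E_r$ is a manifold, and it is thin because $r\geq 3$. The other two claims hold because $T(F)$ has codimension zero in $F\times\R^r$.
\end{proof}

\subsection{Triangulating $T(F)$}
We write $(v,a)$ for the point $(v,a\lambda_v)$ and give it the height
\[
\omega(v,a):=\tfrac12a(a-1)+c_va.
\]
These heights define a regular subdivision of each polytope $T(\sigma)$, and the subdivisions agree on common faces. For $x\in\R^r$, let $M_v(x)$ be the set of those $a\in J_v$ which maximize $a\la\lambda_v,x\ra-\omega(v,a)$. In passing from $a$ to $a+1$, this quantity changes by
\begin{equation}\label{eq:increment}
\la\lambda_v,x\ra-a-c_v.
\end{equation}
So either $M_v(x)$ has one element, or $M_v(x)=\{a,a+1\}$ and $\la\lambda_v,x\ra=a+c_v$. In the second case we say that $v$ is \textbf{doubled} at $x$.

\begin{lemma}\label{lem:triangulation}
The heights $\omega$ define a triangulation of $T(F)$ whose vertices are among the points $(v,a)$. If $\sigma$ has at least $r$ vertices, then the maximal simplices of $T(\sigma)$ are the sets $\{(v,a):v\in\sigma,\ a\in M_v(x)\}$, where $x$ ranges over the points at which exactly $r$ vertices of $\sigma$ are doubled.
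\end{lemma}

\begin{proof}
An affine function on $\sigma\times\R^r$ takes the value $b_v+a\la\lambda_v,x\ra$ at $(v,a)$, for some $b_v\in\R$ and $x\in\R^r$. Hence the cells of the subdivision of $T(\sigma)$ are spanned by the sets $\{(v,a):v\in I,\ a\in M_v(x)\}$, where $I$ is a face of $\sigma$ and $x\in\R^r$. Any $r+1$ of the vectors $\lambda_v$ satisfy a nontrivial rational relation. If $r+1$ vertices were doubled at $x$, we would therefore get a nontrivial rational relation among $1$ and the $c_v$. So at most $r$ vertices of $\sigma$ are doubled, and their vectors are linearly independent. It follows that each of the above sets is affinely independent. Counting dimensions gives the description of the maximal simplices.
\end{proof}

From now on, $T(F)$ carries this triangulation. The projection $T(F)\to F$ is simplicial, and we call the image of a simplex its \textbf{support}. We will need to know when shrinking the sets $J_v$ produces a subcomplex.

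\begin{lemma}\label{lem:subcomplex}
Let $\sigma$ have at least $r$ vertices, and choose $\{a_v,a_v+1\}\subset J_v$ for each $v\in\sigma$. Suppose that whenever $\la\lambda_v,x\ra=a_v+c_v$ holds for $r$ vertices $v$ of $\sigma$, we have
\[
|\la\lambda_w,x\ra-a_w-c_w|<1\qquad\text{for all }w\in\sigma.
\]
Then the complex $T'(\sigma)$ obtained by replacing each $J_v$ with $\{a_v,a_v+1\}$ is a subcomplex of $T(\sigma)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:triangulation}, a maximal simplex of $T'(\sigma)$ comes from a point $x$ as in the hypothesis. For each $w\in\sigma$, the increment~\eqref{eq:increment} is positive for $a\leq a_w-1$ and negative for $a\geq a_w+1$. So $M_w(x)$ is the same for $J_w$ as for $\{a_w,a_w+1\}$, and $x$ defines the same simplex of $T(\sigma)$.
\end{proof}

\section{Constructing a periodic system of handles}\label{sec:construction}

Here we build a finite complex $H$, independent of $G$, whose $\Z^r$-cover has a handle for each generator and each relation in a presentation of $G$. We first describe the presentations and then thicken them.

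\begin{notation}\label{notation}
In this section and the next, we fix $k\geq 2$ and $e\geq k$, and we set $r=k+1$ and $f=k+1+e$. The construction also depends on a positive integer $L$, which will be chosen in Lemma~\ref{lem:blocks} in terms of $k$ and $e$.
\end{notation}

\subsection{The periodic circuit}
A \textbf{circuit} is a bipartite graph whose nodes are called generators and relations, and in which each relation has degree at most $3$. A \textbf{subcircuit} $\Sigma$ is a finite set of nodes which contains all neighbors of each of its relations. It determines a map
\[
\partial_\Sigma\colon\Z^{\{\text{relations of }\Sigma\}}\longrightarrow\Z^{\{\text{generators of }\Sigma\}},
\]
which sends a relation to the sum of its neighbors.

We start with seven generators at each point of $\Z^r$. For every set of one, two, or three generators whose positions are pairwise at distance at most $1$ in the sup norm, we add a relation joined to exactly those generators, and we place it at the average of their positions. We then subdivide every edge into a path with $4L+1$ edges, whose nodes are equally spaced and are alternately generators and relations. Call the resulting circuit $\td\Gamma$, and write $p(\td u)\in\R^r$ for the position of a node $\td u$.

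Adjacent nodes are at distance at most $1/L$. The group $\Z^r$ acts freely on $\td\Gamma$ by translation, and the quotient $\Gamma$ is a finite connected circuit with no cycle of length less than $10$. All degrees are bounded by a number $\delta$ which depends only on $r$.

\begin{lemma}\label{lem:presentation}
If $2\|G\|\leq n^r$, then there is a subcircuit $\Sigma$ of $\td\Gamma$, with all positions in $[1,n]^r$, such that $\partial_\Sigma$ is injective and has cokernel $G$.
\end{lemma}

\begin{proof}
We work first in the circuit before subdivision. List the points of $\{1,\dots,n\}^r$ so that consecutive points are at distance $1$. Write $G$ as a direct sum of nonzero cyclic groups, and give each summand its own interval in this list. For a summand $\Z$, use one generator at one point.

For a summand $\Z/m$, write $m=\sum_{t=0}^{\ell}\epsilon_t2^{\ell-t}$ in binary, with $\epsilon_0=1$. We use $\ell+1\leq 2\log_2m$ points, numbered from $0$ to $\ell$. At point $0$, take generators $g_0,g_0',h_0$ and relations $g_0+g_0'$ and $g_0'+h_0$. At point $t\geq 1$, take seven generators $g_t',g_t,h_t',h_t'',s_t,s_t',h_t$ and the seven relations
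\begin{gather*}
g_{t-1}+g_t',\qquad g_t'+g_t,\qquad h_{t-1}+h_t',\qquad h_{t-1}+h_t'',\\
h_t'+h_t''+s_t,\qquad \epsilon_tg_t+s_t+s_t',\qquad s_t'+h_t.
\end{gather*}
Each relation expresses one new generator in terms of earlier ones. Together they give $g_t=g_0$, $h_0=g_0$, and $h_t=2h_{t-1}+\epsilon_tg_0$, so that $h_\ell=mg_0$. After adding the relation $h_\ell$, we have a presentation of $\Z/m$ with as many relations as generators, so its matrix is injective. In total we have used at most $2\|G\|$ points.

Finally, with each chosen relation we include all nodes on its subdivided edges. Such a path adds $2L$ generators and $2L$ relations, which say that each new generator is the negative of the previous one. As $2L$ is even, this changes neither the kernel nor the cokernel.
\end{proof}

\subsection{Thickening the circuit}\label{subsec:frame}
Let $P$ be the complex with facets $\{i,i+1,\dots,i+e+1\}$ for $1\leq i\leq\delta(e+2)$. It is an $(e+1)$-ball. Its only interior simplices are the facets and the $e$-simplices shared by consecutive facets. The sets $\{i,\dots,i+e+1\}\setminus\{i+1\}$ with $i\equiv 1\pmod{e+2}$ are $\delta$ pairwise disjoint $e$-simplices in $\partial P$, which we call \textbf{ports}.

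To each node $u$ of $\Gamma$ we assign a ball $H_u$, called a \textbf{piece}, and an attaching region $A_u\subset\partial H_u$. For a generator $g$ and a relation $\rho$, these are
\begin{align*}
H_g&=\Delta^k\times P, & A_g&=\partial\Delta^k\times P,\\
H_\rho&=\Delta^{k+1}\times\Delta^e, & A_\rho&=\partial\Delta^{k+1}\times\Delta^e.
\end{align*}
Orient all of the factors. For each edge $g\rho$ of $\Gamma$, choose a port $\pi$ of $P$ and a facet $\phi$ of $\Delta^{k+1}$. Different edges at $g$ receive different ports, and different edges at $\rho$ receive different facets. We glue $\Delta^k\times\pi\subset H_g$ to $\phi\times\Delta^e\subset H_\rho$ by a product of two simplicial isomorphisms. The first is chosen to carry the orientation of $\Delta^k$ to the boundary orientation of $\phi$. The second is then chosen so that the orientations of $H_g$ and $H_\rho$ fit together.

Let $H$ be the resulting space. Let $A\subset H$ be the union of all the $A_g$ and of the sets $\phi\times\Delta^e\subset H_\rho$, where $\phi$ runs over the facets not used at $\rho$. The cells of $H$ are products of two simplices, and since $\Gamma$ has no short cycles, two pieces meet in a single common cell or not at all. We order the vertices and take the pulling triangulation of every cell. This makes $H$ a simplicial complex without adding vertices.

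\begin{proposition}\label{prop:frame}
The complexes above have the following properties.
\begin{enumerate}
\item $H$ and the $H_u$ are shallow $f$-manifolds, while $A\subset\partial H$ and the $A_u\subset\partial H_u$ are shallow $(f-1)$-manifolds. Moreover, $H$ is orientable and homotopy equivalent to a graph.
\item For a generator $g$ we have $H_g\cap A=A_g$. For any other generator $g'$, the intersection $H_g\cap H_{g'}$ lies in $A_g$ and has dimension at most $f-2$.
\item For a relation $\rho$, the only other pieces that meet $H_\rho$ are those of its neighbors $g$, and $H_\rho\cap H_g\subset\partial H_g$. The region $A_\rho$ is the union of $H_\rho\cap A$ and the sets $H_\rho\cap H_g$, and no $(f-1)$-simplex lies in two of these sets.
\item Every simplex of $H_u$ which is not in $A_u$ has at least $r$ vertices.
\end{enumerate}
\end{proposition}

\begin{proof}
The ports are disjoint, so relation pieces are pairwise disjoint. Two generator pieces can meet only inside a relation piece, in a set $(\phi\cap\phi')\times\Delta^e$ with $\phi\neq\phi'$. This gives (2) and (3). A simplex of $H_u$ outside $A_u$ projects onto the first factor, which has at least $k+1=r$ vertices. This gives (4).

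For (1), fix a relation $\rho$, and let $U_\rho$ be the union of $H_\rho$ and the pieces of its neighbors. This is a neighborhood of $H_\rho$ in $H$. For each port $\pi$, the chosen isomorphism $\pi\to\Delta^e$ extends to a PL homeomorphism $P\to[0,1]\times\Delta^e$ which takes $\pi$ to $\{0\}\times\Delta^e$. Hence
\[
(U_\rho,\,A\cap U_\rho)\cong(N\times\Delta^e,\,N_0\times\Delta^e).
\]
Here $N$ is the ball obtained from $\Delta^{k+1}$ by attaching a prism $\phi\times[0,1]$ to each used facet, and $N_0$ is obtained from the $k$-sphere $\partial N$ by removing the interiors of the disjoint discs $\phi\times\{1\}$. Near a point which is in no relation piece, the pair $(H,A)$ agrees with some $(H_g,A_g)$. So $H$ and $A\subset\partial H$ are manifolds. They are connected because $\Gamma$ and $N_0$ are connected; for $N_0$ we use $k\geq 2$. The gluings make $H$ orientable. It is obtained from the disjoint balls $H_\rho$ by attaching the balls $H_g$ along one ball for each edge of $\Gamma$, so it is homotopy equivalent to $\Gamma$.

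Now let $\tau$ be a simplex of $H_u$ with fewer than $r$ vertices, and thus with at most $e$ vertices. Its projection to the second factor, $P$ or $\Delta^e$, lies in the boundary of that factor. So $\tau\subset\partial H_u$, and $\tau\subset\partial A_u$ if $\tau\subset A_u$. The two local descriptions of $(H,A)$ give the same conclusion for $H$ and $A$.
\end{proof}

Making the same gluings along $\td\Gamma$ produces a regular covering $\td H\to H$ with deck group $\Z^r$. If $\td u$ is a node over $u$, then its piece $\td H_{\td u}$ maps isomorphically onto $H_u$. Parts (2)--(4) of Proposition~\ref{prop:frame} hold in $\td H$ as well.

\section{Attaching handles without new vertices}\label{sec:handles}

We now combine \S\ref{sec:zonotopes} and \S\ref{sec:construction} to prove the following.

\begin{proposition}\label{prop:W}
There is a constant $C=C(k,e)$ such that, for each $n\geq 1$ and each subcircuit $\Sigma$ of $\td\Gamma$ with positions in $[1,n]^r$, there is a triangulated $(f+r)$-manifold $W$ satisfying:
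\begin{enumerate}
\item $W$ has at most $Cn$ vertices.
\item $W$ and $\partial W$ are simply connected.
\item $H_k(W)\cong\operatorname{coker}\partial_\Sigma$ and $H_{k+1}(W)\cong\ker\partial_\Sigma$, and all other reduced homology groups of $W$ vanish.
\end{enumerate}
\end{proposition}

\subsection{Labels and blocks}
Each vertex of $H$ lies in at most four pieces, and the number of vertices in a piece does not depend on $L$. So there is a $K$, independent of $L$, and a coloring $\kappa$ of the vertices of $H$ by $\{1,\dots,K\}$ which is injective on every piece. Set
\[
\lambda_v:=2\big(1,\kappa(v),\dots,\kappa(v)^{r-1}\big).
\]
By the Vandermonde determinant, any $r$ vertices of a piece have linearly independent vectors.

To each vertex $\td v$ of $\td H$, assign the position $p(\td v)$ of some node whose piece contains it, and do so equivariantly. For each vertex $v$ of $H$, fix one lift $\td v_0$ and choose $c_v$ within $1/L$ of $\la\lambda_v,p(\td v_0)\ra$, so that $1$ and the $c_v$ are linearly independent over $\Q$. The translate of $\td v_0$ by $z\in\Z^r$ gets the \textbf{label} $\la\lambda_v,z\ra$. In this way every vertex $\td v$ over $v$ has an even integer label $a(\td v)$, and
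\begin{equation}\label{eq:label}
|a(\td v)+c_v-\la\lambda_v,p(\td v)\ra|\leq 1/L.
\end{equation}

Let $n$ and $\Sigma$ be as in Proposition~\ref{prop:W}. By~\eqref{eq:label}, there is an integer $C_0$, independent of $n$ and $\Sigma$, such that $|a(\td v)|<C_0n$ for every vertex of every piece indexed by $\Sigma$. We complete the decoration of $H$ by setting $J_v=\{-C_0n,\dots,C_0n\}$.

For a node $\td u\in\Sigma$ over $u$, each vertex $v$ of $H_u$ has a unique lift $\td v$ in $\td H_{\td u}$. Let $V_{\td u}$ and $B_{\td u}$ be the complexes $T(H_u)$ and $T(A_u)$, formed with the sets $\{a(\td v),a(\td v)+1\}$ in place of the $J_v$. We call $V_{\td u}$ a \textbf{block}. By Proposition~\ref{prop:manifold}, it is a thin $(f+r)$-manifold, and $B_{\td u}\subset\partial V_{\td u}$ is a thin $(f+r-1)$-manifold.

\begin{lemma}\label{lem:blocks}
If $L$ is large enough in terms of $k$ and $e$, then the following hold.
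\begin{enumerate}
\item Every block is a subcomplex of $T(H)$.
\item Suppose that a simplex lies in two blocks $V_{\td u}$ and $V_{\td u'}$, and that its support has at least $r$ vertices. Then the lifts of this support to $\td H_{\td u}$ and to $\td H_{\td u'}$ coincide.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we apply Lemma~\ref{lem:subcomplex} to each maximal simplex $\sigma$ of $H_u$. The constants $C_1,C_2,C_3$ below depend only on $K$ and $r$. Two nodes whose pieces meet have positions at distance at most $2/L$. So~\eqref{eq:label} gives
\[
|a(\td v)+c_v-\la\lambda_v,p(\td u)\ra|\leq C_1/L\qquad\text{for all }v\in\sigma.
\]
Suppose that $\la\lambda_v,x\ra=a(\td v)+c_v$ for $r$ vertices of $\sigma$. Their vectors form a basis of $\R^r$, taken from a list of $K$ vectors. Hence $\|x-p(\td u)\|\leq C_2/L$, and so $|\la\lambda_w,x\ra-a(\td w)-c_w|\leq C_3/L$ for all $w\in\sigma$. Any $L>C_3$ will do.

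For (2), the two lifts of the support differ by a translation $z\in\Z^r$. Let $v$ be a vertex of the support, and let $a,a'$ be the labels of its two lifts. The sets $\{a,a+1\}$ and $\{a',a'+1\}$ meet, and labels are even, so $a=a'$. This says that $\la\lambda_v,z\ra=0$. These vectors $\lambda_v$ span $\R^r$, so $z=0$.
\end{proof}

We fix such an $L$. The complex $H$ then depends only on $k$ and $e$.

\subsection{The contractible base}
Let $H'$ be a second copy of $H$. Form
\[
F=H\cup(A\times[0,1])\cup H',
\]
where $A\times\{0\}$ is identified with $A\subset H$, and $A\times\{1\}$ with its copy $A'\subset H'$. Triangulate the prisms in $A\times[0,1]$ without new vertices. This manifold is shallow, since a simplex with fewer than $r$ vertices lies in $\partial A\times[0,1]$. We extend the decoration to $F$. The vertices of $H'$ get distinct new colors $\kappa(v)>K$, any admissible numbers $c_v$, and the sets $J_v=\{0,1\}$. In particular, $T(H')$ does not depend on $n$ or $\Sigma$.

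\begin{lemma}\label{lem:cap}
There is a contractible triangulated $(f+r)$-manifold $Y$ with property $(*)$ which contains $T(A')$ as an induced subcomplex lying in $\partial Y$.
\end{lemma}

\begin{proof}
The manifold $T(H')$ is thin, orientable, and homotopy equivalent to a graph, and $T(A')$ is a thin submanifold of codimension zero in its boundary. By Fact~\ref{fact:pl}(2) and general position, a free basis of $\pi_1(T(H'))$ is represented by disjoint circles in $\partial T(H')\setminus T(A')$. By orientability, these circles have product neighborhoods. Attaching $2$-handles along them gives a contractible manifold, which has property $(*)$ by Lemma~\ref{lem:glue}.

Triangulate this manifold so that it contains a subdivision of $T(A')$ as a subcomplex, and attach a collar $T(A')\times[0,1]$ there. Put the original triangulation on the free end of the collar. Then triangulate each prism of the collar by coning from an interior point, in order of increasing dimension. The result is $Y$, and the free end is the required subcomplex.
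\end{proof}

Glue $Y$ to $T(H\cup(A\times[0,1]))$ along $T(A')$. Since $T(A')$ is induced in $Y$, the result is a simplicial complex. Inside it, we define
\[
W_0:=Y\cup T(A\times[0,1])\qquad\text{and}\qquad W:=W_0\cup\bigcup_{\td u\in\Sigma}V_{\td u}.
\]
By Proposition~\ref{prop:manifold} and Lemma~\ref{lem:glue}, $W_0$ is a manifold with property $(*)$, and $W_0\cap T(H)=T(A)$ lies in $\partial W_0$. It is contractible because the inclusion $T(A')\to T(A\times[0,1])$ is a homotopy equivalence.

\begin{proof}[Proof of Proposition~\ref{prop:W}]
Apart from the vertices of the fixed complex $Y$, the complex $W$ has at most $2C_0n+1$ vertices for each vertex of $H$. This proves (1).

Next we add the blocks to $W_0$ one at a time, taking all generators before all relations. Let $X$ be the complex built just before $V_{\td u}$ is added, and assume that $X$ is a simply connected manifold with property $(*)$. We claim that
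\begin{equation}\label{eq:attach}
V_{\td u}\cap X=B_{\td u}\qquad\text{and}\qquad B_{\td u}\subset\partial X.
\end{equation}
Given the claim, Lemma~\ref{lem:glue} shows that $X\cup V_{\td u}$ is a manifold with property $(*)$. It is simply connected because $V_{\td u}$ is contractible and $B_{\td u}$ is connected. So the claim implies that $W$ is a manifold and that (2) holds.

Two kinds of simplices matter for~\eqref{eq:attach}. A simplex of $V_{\td u}$ outside $B_{\td u}$ has support outside $A_u$, and this support has at least $r$ vertices by Proposition~\ref{prop:frame}(4). A maximal simplex of $B_{\td u}$ is supported on an $(f-1)$-simplex of $A_u$, which has $f\geq r$ vertices. So Lemma~\ref{lem:blocks}(2) applies to both kinds: such a simplex can lie in another block only if its lifted support lies in the corresponding piece of $\td H$. It lies in $W_0$ exactly when its support lies in $A$.

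Suppose that $\td u$ is a generator. Then $B_{\td u}\subset T(A)\subset\partial W_0$. By Proposition~\ref{prop:frame}(2), a simplex outside $B_{\td u}$ lies neither in $W_0$ nor in an earlier block. For the same reason, a maximal simplex of $B_{\td u}$ lies in no earlier block, so it still lies in exactly one maximal simplex of $X$. This proves~\eqref{eq:attach} for generators.

Suppose that $\td u$ is a relation, and apply Proposition~\ref{prop:frame}(3). A simplex of $B_{\td u}$ either has support in $A$, or has lifted support in $\td H_{\td g}$ for a neighbor $\td g$ of $\td u$. In the first case it lies in $\partial W_0$. In the second case $\td g\in\Sigma$, and the two blocks use the same labels on their common vertices, so the simplex lies in $\partial V_{\td g}$. Thus $B_{\td u}\subset X$. A simplex outside $B_{\td u}$ lies neither in $W_0$ nor in another block. A maximal simplex of $B_{\td u}$ lies in exactly one of $W_0$ and the earlier blocks, and it lies in the boundary of that one. This proves~\eqref{eq:attach} for relations.

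It remains to prove (3). Let $W_1$ be the union of $W_0$ and the generator blocks. The labels define a section of each block, which is a homotopy equivalence $(H_u,A_u)\to(V_{\td u},B_{\td u})$. By~\eqref{eq:attach} and excision, $H_*(W_1,W_0)$ is concentrated in degree $k$, with basis the cores $\Delta^k\times\{\mathrm{pt}\}$ of the generator blocks. Likewise, $H_*(W,W_1)$ is concentrated in degree $k+1$, with basis the cores $\Delta^{k+1}\times\{\mathrm{pt}\}$ of the relation blocks. The sections agree wherever pieces of $\td H$ meet. So in the boundary of the core of a relation, each used facet is the positively oriented core of a neighboring generator, and each unused facet lies in $W_0$. Thus the boundary map of the triple $(W,W_1,W_0)$ is $\partial_\Sigma$. Since $W_0$ is contractible, (3) follows.
\end{proof}

\section{Closed manifolds with prescribed homology}\label{sec:proof}

To finish, we pass from $W$ to its boundary.

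\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Take $e=d-2k-1$. Then $e\geq k$ and $f+r=d+1$. Let $n=\lceil(2\|G\|)^{1/(k+1)}\rceil$, choose $\Sigma$ by Lemma~\ref{lem:presentation}, and let $W$ be given by Proposition~\ref{prop:W}. Then $M=\partial W$ is a closed simply connected triangulated $d$-manifold with $O(\|G\|^{1/(k+1)})$ vertices.

The only nonzero reduced homology group of $W$ is $H_k(W)\cong G$, so $H^i(W)=0$ for $i>k+1$. By Lefschetz duality, $H_j(W,M)\cong H^{d+1-j}(W)=0$ for $j<d-k$. Therefore
\begin{equation}\label{eq:range}
H_j(M)\cong H_j(W)\qquad\text{for }j\leq d-k-2.
\end{equation}
Since $d-k-2\geq 2k-1\geq k$, we get $H_k(M)\cong G$, and $M$ is $(k-1)$-connected by the Hurewicz theorem.
\end{proof}

A free group needs no relations, and this saves one dimension.

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
We keep $r=k+1$ and run \S\ref{sec:handles} with simpler input. Let $\td\Gamma$ have one generator at each point of $\Z^r$ and no relations, so that $\Gamma$ is a single node $g$. Put
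\[
H=H_g=\Delta^k\times\Delta^{d-2k},\qquad A=A_g=\partial\Delta^k\times\Delta^{d-2k},\qquad\td H=H\times\Z^r,
\]
triangulated without new vertices, and put $f=d-k$. A simplex with at most $k$ vertices projects into the boundary of each factor, because $d-2k\geq k$. So all four parts of Proposition~\ref{prop:frame} hold. The manifold $T(H')$ is already contractible, so we may take $Y=T(H')$ and work inside $T(F)$. Let $\Sigma$ consist of $b$ generators in $[1,n]^r$, where $n=\lceil b^{1/(k+1)}\rceil$. The proof of Proposition~\ref{prop:W} then gives a triangulated $(d+1)$-manifold $W\subset T(F)$ with $O(n)$ vertices. Both $W$ and $\partial W$ are simply connected, and the reduced homology of $W$ is $\Z^b$ in degree $k$.

We now identify $W$. Here $F\cong S^k\times\Delta^{d-2k}$, which embeds in $\R^{d-k}$. So $W\subset F\times\R^r$ embeds in $\R^{d+1}$. There is a homotopy equivalence from a wedge $Z$ of $b$ spheres of dimension $k$ to $W$, and by general position we may assume that it embeds $Z$ in the interior of $W$. Let $N$ be a regular neighborhood of $Z$ in the interior of $W$. The cobordism $\overline{W\setminus N}$ and both of its ends are simply connected, and $H_*(\overline{W\setminus N},\partial N)\cong H_*(W,N)=0$. As $d+1\geq 7$, the PL $h$-cobordism theorem~\cite[Chapter 6]{rourke-sanderson} gives $W\cong N$.

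Any two PL embeddings of a compact $k$-dimensional polyhedron in $\R^{d+1}$ differ by a PL homeomorphism of $\R^{d+1}$ when $d+1\geq 2k+2$~\cite{gugenheim}. By uniqueness of regular neighborhoods, $N$ is therefore a boundary connected sum of $b$ copies of $S^k\times D^{d+1-k}$. Its boundary is the connected sum in the statement.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:several} and~\ref{cor:count}]
The lower bound in Corollary~\ref{cor:several} comes from Lemma~\ref{lem:lower}. For each nonzero $G_j$, let $M_j$ be the $d$-manifold constructed above with $H_j(M_j)\cong G_j$. By~\eqref{eq:range}, it has no other reduced homology in degrees up to $d-j-2$, and $d-j-2\geq k$. We form the connected sum of $\partial\Delta^{d+1}$ and the $M_j$ by removing facets and identifying their boundaries. This adds no vertices and gives the upper bound.

For Corollary~\ref{cor:count}, take $k=\lfloor(d-1)/3\rfloor$, so that $k+1=\lceil d/3\rceil$. If $c>0$ is small and $n$ is large, then Theorem~\ref{thm:main}(1) realizes each group $\Z/m$ with $2\leq m\leq 2^{2cn^{k+1}}$ as $H_k$ of a manifold with at most $n$ vertices.
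\end{proof}

\begin{remark}\label{rmk:dimension}
In the free case, $\dim W\geq 3k+1$ is the sum of three contributions. The core of a handle takes $k$ dimensions. The zonotopes take $k+1$ dimensions, which creates room for $n^{k+1}$ handles. The second factor of $H$ takes at least $k$ more, which keeps the degenerate zonotopes on the boundary of the attaching region. A proof of Conjecture~\ref{conj:range} along these lines would have to make some of these directions serve two purposes.
\end{remark}

\section{Further Questions}\label{sec:questions}

The first cases of Question~\ref{q:betti} that we leave open have $k=2$ and $d\in\{4,5\}$.

\begin{question}
Are there triangulated closed $4$-manifolds, or $5$-manifolds, with $n$ vertices and $\beta_2$ of order $n^3$? Can $\beta_2/n^2$ at least be unbounded?
\end{question}

\noindent Dimension $4$ looks the harder of the two. A triangulated $4$-sphere has only $O(n^2)$ facets, so it cannot hold the attaching regions of $n^3$ handles at once.

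Our constants are large, and we have not tried to reduce them. It would be interesting to know how close one can get to~\eqref{eq:kuhnel} itself.

\begin{question}
Fix $k\geq 2$ and $d\geq 3k$. Does the largest value of $\binom{d+2}{k+1}\beta_k\big/\binom{n}{k+1}$ among triangulated closed $d$-manifolds with $n$ vertices tend to $1$ as $n\to\infty$?
\end{question}

Finally, Theorem~\ref{thm:main}(1) produces one manifold for each group. We could instead prescribe the manifold.

\begin{question}
Fix $k\geq 2$ and $d\geq 3k+1$. Let $M$ be a closed $(k-1)$-connected PL $d$-manifold with no homology in the degrees $j$ with $k<j\leq d/2$. Under what conditions on its characteristic classes does $M$ have a triangulation with $O(1+\|H_k(M)\|^{1/(k+1)})$ vertices?
\end{question}

\end{document}
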